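\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{bmrk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\bH}{\mathbb H}
\newcommand{\bG}{\mathbf G}\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\bs}{\backslash}\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rk}
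\DeclareMathOperator{\lcm}{lcm}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[]{The growth of torsion in each degree for compact arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{torsion in cohomology, analytic torsion, hyperbolic manifolds}
\subjclass{Primary: 11F75, Secondary: 58J52}

\begin{abstract}
Let $X$ be a compact arithmetic hyperbolic manifold of simplest type and of dimension $2n+1$. We show that along certain rays of representations the torsion in the cohomology of $X$ concentrates in degree $n+1$, and we determine its exact growth rate. We also prove a vanishing theorem in even dimensions.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $\nu$ and let $(V,q)$ be an anisotropic quadratic space of dimension $d+1\ge3$ over $F$. Suppose that $q$ has signature $(d,1)$ at one real place and is positive definite at the others. Put $\bG=\Res_{F/\Q}\Spin(V)$. Then $\bG(\R)=G\times G_c$, where $G=\Spin(d,1)$ and $G_c$ is compact. A torsion free arithmetic subgroup $\Gamma\subset\bG(\Q)$ defines a compact oriented hyperbolic manifold $X=\Gamma\bs\bH^d$, which is called arithmetic of simplest type.

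Let $M$ be a $\Gamma$-stable lattice in a rational representation of $\bG$. If $d$ is odd and the groups $H^i(X,M)$ are finite, the Cheeger--M\"uller theorem \cite{Mu} gives
\begin{equation}\label{CM}
\log T_X(M)=\sum_i(-1)^{i+1}\log|H^i(X,M)|,
\end{equation}
where $T_X(M)$ is the analytic torsion of $M\otimes\R$ (see \cite{BV}, \cite{MM}). M\"uller and Pfaff \cite{MP1} found the asymptotics of the analytic torsion along rays of highest weights. Since \eqref{CM} is an alternating sum, this does not show which cohomology group is large. Following Bergeron and Venkatesh \cite{BV}, one expects that only the degree $(d+1)/2$ matters. Our aim is to prove this, in every odd dimension, for the rays in the direction of the standard representation.

The lattices are defined as follows. Regard $V$ as a $\Q$-vector space, choose a $\Gamma$-stable lattice $L\subset V$, and let $A=\Sym(L^*)$ be the ring of integral polynomials on $L$. Then $A\otimes\C=\bigotimes_vA^v$, where $v$ runs over the real places of $F$ and $A^v=\bigoplus_mA^v_m$ is the polynomial ring of $V\otimes_v\C$. Let $\cS_m$ and $\cH_m$ be the images of $A$ under the projections to
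\[
\bigotimes_vA^v_m\qquad\text{and}\qquad\bigotimes_v\bigl(A^v_m/q^vA^v_{m-2}\bigr).
\]
They are lattices, because the kernels are defined over $\Q$. A $\Gamma$-stable lattice $E$ in a rational representation of $\bG$ will be called \emph{spinorial} if the non-trivial element of $\ker(G\to\SO(d,1))$ acts by $-1$.

Let $d=2n+1$. Fix $\tau_1\ge\dots\ge\tau_{n+1}>0$ in $\frac12+\Z$. Let $\tau(m)$ be the irreducible representation of $G$ with highest weight
\[
(\tau_1+m)e_1+\tau_2e_2+\dots+\tau_{n+1}e_{n+1},
\]
and let $\tau(m)_\theta$ be its twist by the Cartan involution. Some multiple of $\bigotimes_v(\tau(0)\oplus\tau(0)_\theta)$ is defined over $\Q$. Choose a $\Gamma$-stable lattice $E$ in it. Let $M_m$ be the intersection of $\cH_m\otimes E$ with its Cartan component. Then $M_m\otimes\C$ is a multiple of $\bigotimes_v(\tau(m)\oplus\tau(m)_\theta)$, and all groups $H^i(X,M_m)$ are finite. Put
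\[
C_n:=\frac{n!}{2(2n+1)\pi^n}.
\]
Our main result is the following theorem.

\begin{theo}\label{main}
Let $\dim X=2n+1$. Then
\[
\lim_{m\to\infty}\frac{\log|H^i(X,M_m)|}{m\rk M_m}=
\begin{cases}C_n\vol(X),&i=n+1,\\0,&i\ne n+1.\end{cases}
\]
\end{theo}

By \eqref{CM} the theorem follows from the next two propositions. The first is obtained by the methods of \cite{MP1}.

\begin{prop}\label{analytic}
Let $\dim X=2n+1$. As $m\to\infty$ we have
\[
\log T_X(M_m)=(-1)^nC_n\vol(X)\,m\rk M_m+O(\rk M_m).
\]
\end{prop}

The second contains the new information. For a finite abelian group $H$, let $H_{>P}$ be the sum of its $p$-primary parts with $p>P$.

\begin{prop}\label{vanish}
Let $\dim X=2n+1$ and $i\ne n+1$. Then $\log|H^i(X,M_m)|=o(m\rk M_m)$. Moreover there is $C>0$ such that $\log|H^i(X,M_m)_{>Cm}|=O(\rk M_m)$.
\end{prop}

Thus at large primes we save the full factor $m$. In even dimensions the torsion is negligible in all degrees.

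\begin{theo}\label{even}
Let $\dim X$ be even and let $E$ be any spinorial lattice. Then for every $i$
\[
\log|H^i(X,\cS_m\otimes E)_\tors|=o(m\rk\cS_m).
\]
\end{theo}

For hyperbolic $3$-manifolds, the concentration in degree $2$ along symmetric powers is due to Marshall and M\"uller \cite{MM}. In that case only coinvariants have to be estimated. In higher dimensions M\"uller and Pfaff \cite{MP2} proved exponential growth for a product of cohomology groups over several degrees, and conjectured the concentration in the middle degree. The analytic torsion of general locally symmetric spaces is treated in \cite{BMZ}. For torsion growth in the presence of cusps see \cite{PR}, \cite{MR}, \cite{Be}. We know of no earlier work that determines the growth rate in each degree, along a ray of representations, for a compact hyperbolic manifold of dimension at least $4$.

We stress that our rays have direction $e_1$ and half-integral initial point. The rays of \cite{MP1} have direction $e_1+\dots+e_{n+1}$. We do not prove the concentration for them, nor the conjecture of \cite{MP2} as stated there (see Remark \ref{limits}).

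We now describe the proof of Proposition \ref{vanish}. Let $N=\rk L$. The generators of $\Gamma$ act on polynomials of degree $\le m$ with norm $e^{O(m)}$, and this gives the trivial bound $O(m\cdot m^N)$ for the logarithm of the torsion. Such a polynomial is determined by its jets of order $m/T$ at $O(T^N)$ lattice points. The stabilizer of a spacelike lattice point acts on these jets with norm only $e^{O(m/T)}$. It is the fundamental group of a totally geodesic hypersurface, and the hypersurfaces that occur have total volume $O(T^N)$. So passing to jets preserves the size of the chain complex and divides the exponent by $T$.

The relations among the jets are supported on lines, the relations among those on planes, and so on. We organize them by means of the Cousin complex. Below the middle degree, all homology groups of the submanifolds that enter are finite, and we gain the factor $T$. The interpolation has denominators at the primes up to $O(T)$, which are treated separately. Restriction to hypersurfaces then leads from polynomials to the irreducible representations.

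Several ingredients have well-known models. Restriction to totally geodesic submanifolds underlies the Lefschetz theorems of Bergeron and Clozel \cite{BC}. The control of torsion through stabilizers is close in spirit to \cite{ABFG}. Testing the degree of a polynomial on lines is familiar from \cite{RS}. Iwasawa algebras were used in the weight aspect by Marshall \cite{Ma} and Fu \cite{Fu}.

Section \ref{prelim} fixes notation and compares various lattices. Section \ref{smallp} deals with small primes. The resolution by jets is constructed in section \ref{resol}. Section \ref{antor} treats the analytic torsion, and section \ref{proofs} completes the proofs.

\section{Preliminaries}\label{prelim}

\subsection{}
Constants may depend on $\Gamma$, $L$ and $E$, but never on $m$. We put $N=\nu(d+1)$ and identify $V$ with its $\Q$-dual by means of $\Tr_{F/\Q}q$. Weyl's dimension formula gives
\[
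\rk A_{\le m}\asymp m^N,\qquad\rk\cS_m\asymp m^{N-\nu},\qquad\rk M_m\asymp\rk\cH_m\asymp m^{\nu(d-1)}.
\]
It is convenient to work with homology. For every $\Gamma$-lattice $M$, Poincar\'e duality and the universal coefficient theorem give
\begin{equation}\label{dual}
|H^{d-j}(X,M)_\tors|=|H_j(\Gamma,M)_\tors|=|H_{d-j-1}(\Gamma,M^*)_\tors|.
\end{equation}
The group $H_j(\Gamma,M)$ has $O(\rk M)$ generators. So if $\Gamma_1\subset\Gamma$ has finite index, the transfer shows that
\begin{equation}\label{transfer}
\log|H_j(\Gamma,M)|\le\log|H_j(\Gamma_1,M)|+O(\rk M).
\end{equation}
We shall also use the following consequence of Hadamard's inequality (see \cite{So}). If an integer matrix $B$ has rank $r$ and its columns have length at most $\beta$, then
\begin{equation}\label{had}
|(\coker B)_\tors|\le\beta^r.
\end{equation}

\subsection{}
An $F$-subspace $U\subset V$ is \emph{positive} if $q|_U$ is totally positive definite. It defines a totally geodesic subspace $Z_U\subset\bH^d$ of dimension $d-\dim_FU$. The pointwise stabilizer $\Gamma_U$ of $U$ is an arithmetic subgroup of $\bG_U=\Res_{F/\Q}\Spin(U^\perp)$ and acts cocompactly on $Z_U$. If $\Gamma$ is neat, every element which preserves $U$ lies in $\Gamma_U$, since it acts on $U$ with finite order.

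\begin{lem}\label{finite}
Let $d'=\dim Z_U\ge1$ and let $E'$ be a spinorial lattice for $\bG_U$. Then $H_t(\Gamma_U,E')$ is finite unless $t=d'/2$.
\end{lem}
\begin{proof}
The highest weights of $\Spin(d',1)$ which occur in $E'\otimes\C$ have half-integral, hence non-zero, entries. If $d'=1$, a generator of $\Gamma_U$ therefore has no eigenvalue of modulus one. If $d'\ge2$, only the discrete series can have relative Lie algebra cohomology with such coefficients, and it does so only in degree $d'/2$ (\cite[Chapter VI]{BW}, \cite{VZ}). Now apply Matsushima's formula.
\end{proof}

\subsection{}
For $c\in\mathbb N$ put
\[
D_c(m):=(c!)^m\lcm(1,2,\dots,cm)^c.
\]
For two sequences of $\Gamma$-lattices we write $W_m\prec W_m'$ if there are $c$, a number field $F'$ and equivariant maps
\[
W_m\otimes\cO_{F'}\longrightarrow W'_m\otimes\cO_{F'}\longrightarrow W_m\otimes\cO_{F'}
\]
whose composite is multiplication by $D_c(m)$. Tensoring with $\cO_{F'}$ replaces a lattice by a fixed number of copies of itself, so we suppress it. The relation is transitive. It is preserved by duality and by tensoring with a fixed lattice. It implies that
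\begin{equation}\label{subq}
W_m/D'W_m\ \text{is a subquotient of}\ W'_m/D_c(m)D'W'_m\quad\text{for every }D'\in\mathbb N.
\end{equation}

\begin{lem}\label{compare}
{\rm(a)} $A_{\le m}\prec A_{\le m}^*\prec A_{\le m}$.

{\rm(b)} $\cS_m^{\oplus m^\nu}\prec A_{\le3\nu m}$.

{\rm(c)} Let $U\ne0$ be positive with $\dim Z_U\ge2$. Let $A'$ be the polynomial ring of $L\cap U^\perp$ and $N'=\dim_\Q U^\perp$. There are $a_m,b_m\in\mathbb N$ with $b_mm^{N'}/a_m=O(\rk\cH_m)$ such that $\cH_m^{\oplus a_m}\prec(A'_{\le3\nu m})^{\oplus b_m}$ as $\Gamma_U$-lattices.

{\rm(d)} $M_m\prec\cH_m\otimes E$.
\end{lem}
\begin{proof}
Choose $F'$ so that every $q^v$ becomes a sum of squares, in coordinates adapted to $U\oplus U^\perp$ in case (c). In degree $O(m)$ this change of coordinates has denominators dividing some $D_c(m)$. So we may measure denominators with respect to the new monomials.

(a) The equivariant isomorphism $A_k^*\otimes\Q\to A_k\otimes\Q$ maps the dual basis to the monomials multiplied by multinomial coefficients. These divide $\lcm(1,\dots,k)^N$.

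(b) We treat more generally $\bigotimes_vA^v_{k_v}$ with $k_v\le m$. Multiplication by $\prod_v(q^v)^{i_v}$, $1\le i_v\le m$, embeds it into $m^\nu$ different multidegrees of $A_{\le3\nu m}$. It remains to find an equivariant left inverse of $q^i\colon\Z[y]_k\to\Z[y]_{k+2i}$, where $q=\sum y_l^2$ and $i,k\le m$, whose denominators divide some $D_c(m)$.

Division with remainder gives a linear left inverse over $\Z$. Average it over the compact group $\SO(d+1)$. In Euler angles, the Haar measure is a product of probability measures proportional to $|\sin\vartheta|^ed\vartheta$ on the circle, with $0\le e<d$. Hence the entries of the average are integral combinations of products of $\binom{d+1}2$ numbers of the form
\[
\frac{(1/2)_a\,((e+1)/2)_b}{((e+2)/2)_{a+b}},\qquad a,b=O(m),
\]
where $(x)_a=x(x+1)\cdots(x+a-1)$. At an odd prime $p$ the numerator is divisible by $a!\,b!$, and the denominator has valuation at most $v_p((a+b)!)+\log_p(Cm)$. So the quotient has valuation at least $-2\log_p(Cm)$. At $p=2$ its valuation is at least $-Cm$. This proves (b).

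(c) Let $u=\dim_FU$ and let $y_1,\dots,y_u$ be the coordinates on $U$ at the place $v$. Eliminating $y_1^2$ gives an equivariant decomposition
\[
A^v_m/q^vA^v_{m-2}=\bigoplus_{\alpha_1\le1}y^\alpha A'^{\,v}_{m-|\alpha|}.
\]
If $u\ge2$, every degree occurs $O(m^{u-2})$ times, and we take $a_m=1$, $b_m=O(m^{\nu(u-2)})$. If $u=1$, there are two summands, and the proof of (b) allows us to take $a_m=m^\nu$, $b_m=2^\nu$.

(d) A fixed multiple of the Casimir element of $\bG$ preserves $\cH_m\otimes E$. The highest weights which occur are within a bounded distance of $me_1$ at each place. So it has a bounded number of eigenvalues, and their differences are integers of size $O(m)$. The Cartan component is the eigenspace of the largest one. The Lagrange projector onto it has denominators dividing some $D_c(m)$.
\end{proof}

\section{Small primes}\label{smallp}

In this section $E$ is a lattice in any rational representation of $\bG$. We show that the denominators $D_c(m)$ do no harm.

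\begin{prop}\label{small}
Let $j\ne d/2$ and $c\in\mathbb N$. There is a sequence $\epsilon_m\to0$ such that for all $b\in\mathbb N$, every subquotient $Q$ of $(A_{\le m}\otimes E/D_c(m))^{\oplus b}$ satisfies
\[
\log|H_j(\Gamma,Q)|\le\epsilon_m\,b\,m^{N+1}.
\]
\end{prop}

Triangulate $X$ and let $B$ be the combinatorial Laplacian in degree $j$. It is an $r\times r$ matrix over $\Z\Gamma$, and it is injective on $\ell^2(\Gamma)^r$ by \cite{Do}. For a finite $\Gamma$-module $Q$ put
\[
\kappa(Q):=\log|\ker(B|Q^r)|=\log|\coker(B|Q^r)|.
\]
The two expressions show that $\kappa$ does not increase on passing to submodules and quotients. It is subadditive in extensions. Since $B$ preserves the cycles and acts by zero on homology, we have $\log|H_j(\Gamma,Q)|\le\kappa(Q)$. So we only have to estimate $\kappa(A_{\le m}\otimes E/D_c(m))$.

\begin{lem}\label{fixedp}
For a fixed prime $p$ we have $\kappa(A_{\le m}\otimes E/p^{cm})=o(m^{N+1})$.
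\end{lem}
\begin{proof}
Let $K$ be the closure of $\Gamma$ in $\bG(\Q_p)$. Let $K_0$ be an open normal uniform subgroup and put $K_i=K_0^{p^i}$. We use Harris's theorem \cite[Theorem 2.1]{BLLS}: for $R=\Z_p$ or $\F_p$, the $K_i$-coinvariants of a finitely generated $R[[K_0]]$-module of rank $\rho$ have $R$-rank $(\rho+o(1))[K_0:K_i]$.

By L\"uck's approximation theorem \cite{Lu}, $B$ has corank $o([K:K_i])$ on $\Q[K/K_i]^r$. Hence its cokernel over $\Z_p[[K]]$ is a torsion $\Z_p[[K_0]]$-module. So there is a matrix $B'$ over $\Z_p[[K]]$ with
\[
B'B=p^wa\cdot1,\qquad a\in\Z_p[[K_0]],\quad a\not\equiv0\bmod p.
\]
By Harris's theorem, the kernel of $a$ on $\F_p[K_0/K_i]$ has dimension $\eta_i[K_0:K_i]$ with $\eta_i\to0$. A finite $\F_p[[K_i]]$-module $W$ is an iterated extension of trivial modules. Therefore
\begin{equation}\label{induced}
\dim\ker\bigl(a|\Ind_{K_i}^{K_0}W\bigr)\le\eta_i\dim\Ind_{K_i}^{K_0}W.
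\end{equation}

We now choose a lattice whose reduction is nearly induced. Let $\cO$ be the unramified extension of $\Z_p$ of degree $N$, with basis $\theta_1,\dots,\theta_N$. Let $Y\subset L\otimes\cO$ be the compact open set of all $\sum_ly_l\otimes\theta_l$, where $(y_l)$ is a basis of $L\otimes\Z_p$. It is a principal homogeneous space for $\GL(L\otimes\Z_p)$, so $K_0$ acts freely on it. Let $\tilde A_m$ be the module of polynomials of degree $\le m$ over $\cO[1/p]$ with integral values on $Y$. Since $Y$ contains a coset of $p(L\otimes\cO)$, Newton's interpolation formula gives
\begin{equation}\label{newton}
p^{2m}\tilde A_m\subset A_{\le m}\otimes\cO\subset\tilde A_m.
\end{equation}

The space $\tilde A_m/p$ consists of $\cO/p$-valued functions on $Y$. Fix $i$ and choose a $K_i$-stable open and closed subset $Y_i$ whose translates under $K_0/K_i$ partition $Y$. By the $p$-adic Stone--Weierstrass theorem \cite{Ka}, its characteristic function lies in $\tilde A_{m_0}/p$ for some $m_0$. Let $W\subset\tilde A_m/p$ consist of the functions supported on $Y_i$. Multiplying by the translates of the characteristic function, we see that
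\[
\tilde A_{m-m_0}/p\ \subset\ \Ind_{K_i}^{K_0}W\ \subset\ \tilde A_m/p.
\]
Thus the induced module has codimension $O(m^{N-1})$. Apply \eqref{induced} to $W\otimes E$ and then let $i\to\infty$. It follows that the kernel of $a$ on $\tilde A_m\otimes E/p$ has dimension $o(m^N)$. Hence the kernel of $p^wa$ on $\tilde A_m\otimes E/p^{(c+2)m}$ has length $O(m^N)+o(m^{N+1})$. By \eqref{newton}, $A_{\le m}\otimes E/p^{cm}$ is a subquotient of this module.
\end{proof}

\begin{lem}\label{mediump}
Let $\epsilon>0$. Uniformly for primes $\epsilon m<p\le cm$ we have
\[
\kappa(A_{\le m}\otimes E/p)=o(m^N)\log p.
\]
\end{lem}
\begin{proof}
Let $b=\lceil1/\epsilon\rceil$. A non-zero polynomial over $\F_p$ which vanishes to order $b$ at every point of $L/pL$ has degree at least $bp>m$ \cite{DKSS}. So $A_{\le m}/p$ embeds into the sum of the spaces of jets of order $<b$ at these points. This sum is an iterated extension of the modules $\F_p[L/pL]\otimes A_i$, $i<b$. It therefore suffices to treat $\F_p[L/pL]\otimes W$ for a fixed lattice $W=A_i\otimes E$.

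Let $B_W$ be the matrix over $\Z\Gamma$ obtained by twisting $B$ with $W$. It is injective on $\ell^2$. This is a special case of \cite{BJ}, and can be seen as follows. Apply \eqref{induced} at one fixed prime. It shows that $a$, and hence $B$, has a kernel of dimension $o([K:K_i])$ on $\Q[K/K_i]\otimes W$, after extension to the $p$-adic field. Now use L\"uck's theorem.

As $p\to\infty$, the proportion of points of $L/pL$ fixed by a given $\gamma\ne1$ tends to zero. By the approximation theorem for sofic approximations \cite{ES}, $B_W$ has corank $o(p^N)$ on $\Q[L/pL]$. Its columns have bounded length. So by \eqref{had} the corank modulo $p$ exceeds the rational corank by at most $O(p^N/\log p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
The primes $p\le c$ are covered by Lemma \ref{fixedp}. For $p>c$ the $p$-part of $D_c(m)$ is at most $(cm)^c$. By the trivial bound and Chebyshev's estimate, the primes $c<p\le\epsilon m$ contribute $O(\epsilon m^{N+1})$. The primes $\epsilon m<p\le cm$ divide $D_c(m)$ to a bounded power, and $\sum_{p\le cm}\log p=O(m)$. By Lemma \ref{mediump} they contribute $o(m^{N+1})$. Finally let $\epsilon\to0$.
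\end{proof}

\section{A resolution by jets}\label{resol}

In this section $\Gamma$ is neat and $2j+2\le d$. A \emph{flat} is an affine $\Q$-subspace $\ell\subset V$, and $\ell_0$ denotes its direction. We call $\ell$ positive if its $F$-span $U$ is positive. We then write $Z_\ell=Z_U$ and $\Gamma_\ell=\Gamma_U$. The group $\Gamma_\ell$ is the stabilizer of $\ell$ and fixes it pointwise. If $\dim\ell=s$ and $0\notin\ell$, then
\begin{equation}\label{dimZ}
d-s-1\le\dim Z_\ell\le d-1.
\end{equation}
Put $L_\ell=L/(L\cap\ell_0)$ and $J_k(\ell)=(\Sym^{<k}L_\ell^*)^*$. Fix an open ball $\mathcal B\subset\bH^d$ whose $\Gamma$-translates cover $\bH^d$.

\begin{prop}\label{resolution}
There is $C\in\mathbb N$ with the following property. Let $m\ge T\ge1$ be integers and put $\delta=(CT)!$. For $0\le s\le j$ there are a $\Gamma$-invariant set $\cF_s$ of positive $s$-dimensional flats not containing $0$ and an integer $k_s\le Cm/T$ such that:

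{\rm(i)} At most $CT^{N-s}$ flats $\ell\in\cF_s$ satisfy $Z_\ell\cap\mathcal B\ne\emptyset$. Their directions lie in a finite set which is independent of $m$ and $T$.

{\rm(ii)} There is $c$, depending on $T$ but not on $m$, such that for every $\Gamma$-lattice $W$
\[
\log\bigl|\delta^{cm}H_j(\Gamma,A_{\le m}^*\otimes W)\bigr|\le C\sum_{s=0}^jm^s\sum_{\ell\in\Gamma\bs\cF_s}\log\bigl|H_{j-s}(\Gamma_\ell,J_{k_s}(\ell)\otimes W)\bigr|.
\]
\end{prop}

The proof occupies \S\S\ref{hyper}--\ref{concl}. Constants denoted by $C$ or implied by $O(\cdot)$ are independent of $T$. Constants denoted by $c$ may depend on $T$.

\subsection{}\label{hyper}
We first choose the flats. Lift a simplicial triangulation of $X$ to $\bH^d$. To every $d$-simplex attach $\beta$ indices in an equivariant way, where $\beta$ depends only on $N$ and is fixed in \S\ref{local}. For a simplex $S$, let $I(S)$ be the set of indices attached to the $d$-simplices containing $S$. Distinct elements of $I(S)$ lie in distinct $\Gamma$-orbits. If $S'$ is a face of $S$, then $I(S)\subset I(S')$.

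\begin{lem}\label{position}
There are $Q\in\mathbb N$ and an equivariant family $h_a\in L^*$ with the following property. For every $T$, every $S$ and every choice of $t_a\in\{1,\dots,T\}$, consider the hyperplanes $h_a=QT+t_a$, $a\in I(S)$. Then:

{\rm(a)} Any $N$ of the $h_a$ are linearly independent, and no $N+1$ of the hyperplanes meet.

{\rm(b)} For $s<d$, any $N-s$ of the hyperplanes meet in a positive flat.
\end{lem}
\begin{proof}
Write $V\otimes_\Q\R=V_1\oplus V_c$, where $V_1$ has signature $(d,1)$. Choose equivariantly timelike vectors $x_a\in V_1$, and vectors $u_a\in V_c$ such that any $N-d$ of the $(1,u_a)$, $a\in I(S)$, form a basis of $\R\oplus V_c$. Number the orbits of indices by $i(a)$ and put $h_a=(\mu^{i(a)}x_a,u_a)$.

Let $I\subset I(S)$ with $|I|>N-d$. There is a non-trivial relation $\sum_{a\in I}\alpha_a(1,u_a)=0$. If $\mu$ is large, a single term dominates in $\sum\alpha_a\mu^{i(a)}x_a$. There are only finitely many orbits of sets $I$. So for large $\mu$ and every $I$,
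\begin{equation}\label{timelike}
\textstyle\sum_{a\in I}\alpha_ah_a\ \text{is a timelike vector of $V_1$ for some $\alpha$ with}\ \sum_{a\in I}\alpha_a=0.
\end{equation}
Since the $(1,u_a)$ span, \eqref{timelike} persists under small perturbations of the $h_a$. So we may take the $h_a$ rational, with any $N$ of them and any $N+1$ of the vectors $(h_a,1)$ independent. Multiply them by a common denominator.

For large $Q$, the forms $h_a/(1+t_a/QT)$ are so close to the $h_a$ that they still have all these properties. They take the common value $QT$ on the given hyperplanes. This gives (a). It also shows that the timelike vector in \eqref{timelike} is orthogonal to the intersection, which gives (b).
\end{proof}

We call these intersections the flats of $S$. Let $\cF_s$ be the set of $s$-dimensional flats of all simplices. The determinants involved in (a) are non-zero integers of size $O(T)$, so they divide $\delta$ if $C$ is large.

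There is a fixed integer $C_0$ such that every $\ell\in\cF_s$ contains a point $y\in C_0^{-1}L$ with $\Tr q(y)=O(T^2)$, and $\ell_0$ has a basis in $L$ on which $\Tr q=O(1)$. Indeed, this is clear for finitely many simplices, and the statement is $\Gamma$-invariant. Suppose that $x\in Z_\ell\cap\mathcal B$. On the span of $\ell$, the form $\Tr q$ agrees with its positive definite majorant at $x$. The majorants at the points of $\mathcal B$ are uniformly equivalent. So $\ell_0$ lies in a fixed finite set, and $y$ has length $O(T)$ for a fixed Euclidean norm. This leaves $O(T^{N-s})$ cosets of $\ell_0$ and proves (i).

If $\ell'\subset\ell$, then $Z_\ell\subset Z_{\ell'}$. Hence the same argument shows that
\begin{equation}\label{subflats}
\text{every $\ell\in\cF_s$ contains $O(T)$ flats of $\cF_{s-1}$.}
\end{equation}

\subsection{}\label{local}
We recall the Cousin complex of the affine space $V$ (\cite[Chapter IV]{Ha}, \cite{Li}). For an irreducible subvariety $\ell$ of dimension $s$, let $\cC(\ell)$ be the local cohomology in degree $N-s$ of the sheaf of top forms at the generic point of $\ell$. The groups $\cC_s=\bigoplus_{\dim\ell=s}\cC(\ell)$ form a $\Gamma$-equivariant complex with differential $\partial$.

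Elements of $\cC(\ell)$ are written as generalized fractions $[\eta\,|\,z_1,\dots,z_{N-s}]$, where $\eta$ is a top form regular along $\ell$ and the $z_i$ are a system of parameters. They are alternating in the $z_i$. Suppose that $\ell'\subset\ell$ has codimension one, that near $\ell'$ the $z_i$ cut out $\ell$ and $z$ cuts out $\ell'$ in $\ell$, and that $\eta$ is regular along $\ell'$. Then the $\ell'$-component of $\partial[\eta/z\,|\,z_1,\dots,z_{N-s}]$ is $[\eta\,|\,z_1,\dots,z_{N-s},z]$. The sum of the Grothendieck residues pairs $\cC_0$ with $A\otimes\Q$. We denote by $\omega$ the volume form of $L$.

Put $k=\lceil m/T\rceil$ and $e=kT$, so that $m\le e\le2m$. Define
\[
g_a=\prod_{t=1}^T(h_a-QT-t),\qquad f_a=g_a^k,
\]
\[
k_s=2^{N-s}(N+1)k,\qquad m_1=m+2,\qquad m_s=m_{s-1}+Tk_s\quad(s\ge2).
\]
Choose $\beta_0$, depending only on $N$, such that $m':=\beta_0e\ge m_s+Ne$ for $1\le s\le N$. Put $\beta=\beta_0+2N+1$. Then
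\[
e_S:=|I(S)|e-m'-N-1\ge Ne.
\]

For $I\subset I(S)$, let $C_I(S)$ be the part of degree $e_S$ of the quotient of $A[y_0]$ by the homogenizations of the $f_a$, $a\in I$. With the alternating sum of the restriction maps, the groups
\[
C_s(S)=\bigoplus_{|I|=N-s}C_I(S),\qquad0\le s\le N,
\]
form a complex. There is a chain map $C(S)\to\cC$. It sends $g\in C_I(S)$, with $y_0=1$, to
\begin{equation}\label{fraction}
\Bigl[\,g\,\omega\Big/\prod_{a\in I(S)\setminus I}f_a\ \Big|\ (f_a)_{a\in I}\Bigr],
\end{equation}
summed over the flats which make up the common zero set of the $f_a$, $a\in I$. If $S'$ is a face of $S$, multiplication by the $f_a$ with $a\in I(S')\setminus I(S)$ is a chain map $C(S)\to C(S')$. It is compatible with \eqref{fraction}.

Call a sequence of groups or sheaves, indexed by $m$, \emph{negligible} if it is killed by $\delta^{cm}$ for some $c$. This property passes to subquotients and extensions.

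\begin{lem}\label{exact}
For large $c$, the residue maps $C_0(S)$ into $\delta^{-cm}A^*_{\le m'}$. The resulting augmented complex has negligible homology.
\end{lem}
\begin{proof}
Let $K_I$ be the Koszul complex of $(f_a)_{a\in I}$ on $\mathbb P^N_\Z$, and let $\cO_I=\cO/(f_a)_{a\in I}$. By Lemma \ref{position}(a), over $\Z[1/\delta]$ the complex $K_I$ resolves $\cO_I$, and $\cO_I=0$ for $|I|>N$.

We claim that the homology sheaves of $K_I$ which vanish over $\Z[1/\delta]$ for this reason are negligible. For $k=1$ they are coherent, and so are killed by a power of $\delta$. In general, $K_I$ is locally the derived pull-back of $\Z[X_a]/(X_a^k)$ along $X_a\mapsto g_a$. Filter this ring by total degree. Then $K_I$ becomes an iterated extension, with at most $|I|k$ layers, of direct sums of the complex for $k=1$. The claim follows.

The tensor product over $a\in I(S)$ of the cones of $\cO\to K_{\{a\}}$ is, up to a shift, quasi-isomorphic to $\cO(-|I(S)|e)$. Hence, up to negligible sheaves,
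\[
\cO(e_S)\longrightarrow\bigoplus_{|I|=1}\cO_I(e_S)\longrightarrow\cdots\longrightarrow\bigoplus_{|I|=N}\cO_I(e_S)
\]
is a resolution of $\cO(-m'-N-1)$. Since $e_S\ge Ne$, all terms of $K_I(e_S)$ with $|I|\le N$ are sums of line bundles of non-negative degree. So, up to negligible groups, $\cO_I(e_S)$ has global sections $C_I(S)$ and no higher cohomology. Thus $C(S)$ computes the cohomology of $\cO(-m'-N-1)$, up to negligible groups. By Serre duality this cohomology is $A^*_{\le m'}$, concentrated in degree $N$. By the compatibility of local and global duality, the edge map is, up to sign, the sum of the residues.
\end{proof}

\subsection{}\label{sub}
Next we enclose the images of all $C(S)$ in a small subcomplex of $\cC$. Let $\ell\in\cF_s$. The trace form is positive definite on $\ell_0$, so there is an orthogonal projection $V\to\ell$. It commutes with $\Gamma_\ell$. Use it to introduce coordinates $(w,z)$, where $w$ is pulled back from $\ell$, and $z$ is a basis of $L_\ell^*$, translated so as to vanish on $\ell$. Then $\cC(\ell)$ has the basis $[\omega\,|\,z_1^{\alpha_1+1},\dots,z_{N-s}^{\alpha_{N-s}+1}]$ over the function field $\Q(\ell)$. The elements with $|\alpha|<k_s$ span a copy of $J_{k_s}(\ell)$ over $\Z$. The group $\Gamma_\ell$ acts trivially on $\Q(\ell)$.

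Let $s\ge1$ and suppose that $\ell$ is a flat of $S$, cut out by the indices in $I$. Put $\Phi=\prod_{a\in I(S)\setminus I}g_a|_\ell$. Let $R_S(\ell)$ be the group of all functions
\[
g|_\ell/\Phi^{k_s},\qquad g\in A,\quad\deg g\le k_s\deg\Phi-m_s.
\]
Let $R(\ell)$ be the sum of the $R_S(\ell)$ over all such $S$. For $s=0$ put $R(\ell)=\Z$. Only finitely many $\Gamma_\ell$-orbits of simplices occur, so $R(\ell)$ is a lattice. Its elements have negative degree and, by \eqref{subflats}, poles of order at most $k_s$ along $O(T)$ hyperplanes. Therefore
\begin{equation}\label{rankR}
\rk R(\ell)=O(m^s).
\end{equation}
For constants $c_0,\dots,c_j$ put
\[
P_s=\bigoplus_{\ell\in\cF_s}\delta^{-c_sm}R(\ell)\otimes J_{k_s}(\ell)\subset\cC_s,\qquad0\le s\le j.
\]
This is a $\Gamma$-submodule.

\begin{lem}\label{subcomplex}
The $c_s$ can be chosen so that $P$ is a subcomplex and contains the image of $C_s(S)$ for all $S$ and $s\le j$. For large $c$, the residue is a chain map $P\to\delta^{-cm}A^*_{\le m}$.
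\end{lem}
\begin{proof}
We expand in the transversal coordinates. The numbers which have to be inverted are the determinants of the linear coordinate changes, the differences $t-t'$, and the non-zero values of $h_a-QT-t$ at zero-dimensional flats. For large $C$ they involve only primes dividing $\delta$. For fixed $T$ there are finitely many of them, and each occurs to a power $O(m)$. So all denominators divide some $\delta^{cm}$, and we can absorb them by choosing $c_j,c_{j-1},\dots,c_0$ in this order. It remains to check the pole orders and, for flats of positive dimension, the degrees.

Consider the component of \eqref{fraction} at $\ell$. For $a\in I$, the polynomial $f_a$ is the $k$-th power of a linear form in $z$, times a polynomial in $z$ with non-zero constant term. So we have to expand in $z$ up to order less than $Nk$. The coefficients have denominator $\Phi^{(N+1)k}$ and degree at most
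\[
e_S-|I(S)\setminus I|\,e\le Ne-m'\le-m_s.
\]
Since $(N+1)k\le k_s$, the component lies in $P_s$.

Next let $\phi\in R_S(\ell)$. The boundary of an element of $\phi\otimes J_{k_s}(\ell)$ is supported on the flats $\ell'=\ell\cap\{h_a=QT+t\}$ of $S$. Choose $w=(w',u)$, where $u$ vanishes on $\ell'$ and $w'$ is pulled back from $\ell'$. The component at $\ell'$ is obtained by expanding $u^{k_s}\phi$ in $u$ up to order less than $k_s$. The transversal order and the pole orders are then at most $2k_s=k_{s-1}$. If $s\ge2$, then $g_a$ is the only factor of $\Phi$ which is independent of $w'$. So the degree in $w'$ is at most $-m_s+Tk_s=-m_{s-1}$. Hence $\partial P_s\subset P_{s-1}$.

Finally, let $\ell$ be a line, and pair the boundary of an element of $R(\ell)\otimes J_{k_1}(\ell)$ with a polynomial of degree $\le m$. The result is the sum of the residues of a rational function on $\ell$ of degree at most $m-m_1=-2$. This sum vanishes.
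\end{proof}

\subsection{}\label{concl}
We can now prove (ii). Let $\mathcal T$ be the total complex of $\bigoplus_SC(S)$, formed with the simplicial boundary and the maps to the faces. Let $\mathcal T'$ be the subcomplex built from the $C_s(S)$ with $s\le j$. Take $c$ large and consider the maps
\begin{multline*}
H_j(\mathcal T'\otimes_\Gamma W)\longrightarrow H_j(\mathcal T\otimes_\Gamma W)\longrightarrow H_j(\Gamma,\delta^{-cm}A^*_{\le m'}\otimes W)\\
\longrightarrow H_j(\Gamma,\delta^{-cm}A^*_{\le m}\otimes W).
\end{multline*}
The first is surjective, because $\mathcal T/\mathcal T'$ starts in degree $j+1$. By Lemma \ref{exact} the second has negligible cokernel, with an exponent independent of $W$. The third is surjective, because $A_{\le m}$ is a direct summand of the $\Gamma$-module $A_{\le m'}$.

By Lemma \ref{subcomplex} the composite factors through the hyperhomology $H_j(\Gamma,P\otimes W)$. The order of this group is at most $\prod_s|H_{j-s}(\Gamma,P_s\otimes W)|$. Shapiro's lemma and \eqref{rankR} now give (ii). This proves Proposition \ref{resolution}.\qed

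\begin{corollary}\label{gain}
Let $E$ be spinorial. There is a constant $C'$, independent of $m$ and $T$, such that
\[
\log\bigl|\delta^{cm}H_j(\Gamma,A^*_{\le m}\otimes E)\bigr|\le C'm^{N+1}/T.
\]
\end{corollary}
\begin{proof}
By \eqref{dimZ} we have $\dim Z_\ell>2(j-s)$ for $\ell\in\cF_s$. So by Lemma \ref{finite} the groups on the right of (ii), with $W=E$, are finite.

The nerve of the cover of $Z_\ell$ by the convex sets $\gamma\mathcal B\cap Z_\ell$ is contractible, and $\Gamma_\ell$ acts freely on its ordered simplices. We use these nerves to compute
\[
\bigoplus_{\ell\in\Gamma\bs\cF_s}H_*(\Gamma_\ell,J_{k_s}(\ell)\otimes E).
\]
After translating its first vertex to $\mathcal B$, an ordered $t$-simplex is a tuple $(\ell,\gamma_1,\dots,\gamma_t)$ with $Z_\ell\cap\mathcal B\cap\gamma_1\mathcal B\cap\dots\cap\gamma_t\mathcal B\ne\emptyset$. The $\gamma_i$ lie in a fixed finite set. By (i), the chain groups in degrees $\le j+1$ have rank $O(T^{N-s}k_s^{N-s})=O(m^{N-s})$.

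The boundary maps involve only the maps $L_\ell\to L_{\gamma^{-1}\ell}$ with $\gamma$ in this finite set. These depend only on $\gamma$ and $\ell_0$, so by (i) they are given by a fixed finite list of integer matrices. Hence the columns of the boundary maps have length $e^{O(k_s)}$. By \eqref{had}, the inner sum in (ii) is $O(m^{N-s}\cdot m/T)$.
\end{proof}

\section{The analytic torsion}\label{antor}

In this section we prove Proposition \ref{analytic}. The representation $M_m\otimes\C$ of $\Gamma$ is a sum of representations $\tau\otimes\rho$, where $\tau$ is $\tau(m)$ or $\tau(m)_\theta$ and $\rho$ is unitary. It suffices to treat one summand, with constants independent of $\rho$. Put $\mathsf D=\dim\tau\cdot\dim\rho$.

Let $\sigma_0,\dots,\sigma_n$ be the representations of $\Spin(2n)$ attached to $\tau(m)$ in \cite[\S2.8]{MP1}, and let $w_0$ be the non-trivial restricted Weyl element. Put
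\[
\lambda_0=m+\tau_1+n,\qquad\lambda_k=\tau_{k+1}+n-k\quad(1\le k\le n).
\]
Then $\lambda_k\ge1/2$. Since $\sigma_k$ occurs in $\Lambda^k\C^{2n}\otimes\tau(m)$, we have $\dim\sigma_k=O(\dim\tau)$. By \cite[Lemma 5.4]{MP1}, the Plancherel density of $\sigma_k$ and $w_0\sigma_k$ is $P_k(i\lambda)$, where
\begin{equation}\label{planch}
P_k(t)=(-1)^{n+k}\frac{n!}{4\pi^{n+1}}\dim\tau\prod_{l\ne k}\frac{t^2-\lambda_l^2}{\lambda_k^2-\lambda_l^2}.
\end{equation}
Here the sign is fixed by the positivity of the density. The constant, which depends only on $n$, is fixed by the leading term $(4\pi t)^{-d/2}$ of the scalar heat kernel. Since only $\lambda_0$ is large, we have $P_k(i\lambda)=O(\dim\tau\,(1+\lambda^2)^n)$.

Let $\Delta_p$ be the Laplacian on $p$-forms for an admissible metric, and put
\[
K(t)=\sum_p(-1)^pp\Tr e^{-t\Delta_p}.
\]
Only unitary representations of $G$ which are non-trivial on the kernel of $G\to\SO(d,1)$ contribute to $K(t)$. All of them are unitary principal series. Indeed, $G$ has no discrete series, and a non-tempered Langlands quotient can be unitary only if its parameter satisfies $w_0\sigma\cong\sigma$ \cite[Chapter XVI]{Kn}. This fails for half-integral $\sigma$. The character computation in \cite[\S4]{MP1} therefore gives
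\[
K(t)=\sum_{k=0}^n(-1)^{k+1}e^{-t\lambda_k^2}\,\Theta_k(t),\qquad\Theta_k(t)=\sum_{\lambda\in\R}m_\rho(\pi_{\sigma_k,\lambda})e^{-t\lambda^2},
\]
where $m_\rho$ denotes the multiplicity in $L^2(\Gamma\bs G,\rho)$.

By \cite[Proposition 2.2]{MP1}, $\sigma_k+w_0\sigma_k$ is the restriction of a virtual representation of $\Spin(d)$. The Selberg trace formula for the corresponding heat kernel (see \cite{BO}, \cite{Fr}) reads
\[
\Theta_k(t)=2\dim\rho\vol(X)\int_\R e^{-t\lambda^2}P_k(i\lambda)\,d\lambda+H_k(t),
\]
where
\[
|H_k(t)|\le C\dim\rho\,\dim\sigma_k\;t^{-1/2}\sum_{[\gamma]\ne1}l(\gamma)e^{-l(\gamma)^2/4t}.
\]
The sum runs over the conjugacy classes, and $l(\gamma)$ is the translation length. The number of classes with $l(\gamma)\le R$ grows at most exponentially in $R$. So there is $c>0$ with $H_k(t)=O(\mathsf De^{-c/t})$ for $t\le1$. In particular $\Theta_k(1)=O(\mathsf D)$.

Let $I(t)$ be the contribution of the Plancherel integrals to $K(t)$. The functions $\Theta_k$ are non-negative and decreasing. Hence $K(t)$ and $I(t)$ are both $O(\mathsf De^{-t/4})$ for $t\ge1$. It follows that
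\[
\int_0^\infty|K(t)-I(t)|\,\frac{dt}t=O(\mathsf D).
\]
Evaluating the Mellin transform of $I(t)$ by \cite[Proposition 5.5]{MP1}, we obtain
\[
\log T_X(\tau\otimes\rho)=2\pi\vol(X)\dim\rho\sum_{k=0}^n(-1)^k\int_0^{\lambda_k}P_k(t)\,dt+O(\mathsf D).
\]
The integral of the product in \eqref{planch} over $[0,\lambda_k]$ is $m/(2n+1)+O(1)$ for $k=0$, and $O(1)$ for $k\ge1$. This proves Proposition \ref{analytic}.\qed

\section{Proof of the main results}\label{proofs}

By \eqref{transfer}, we may assume that $\Gamma$ is neat when we prove upper bounds. We begin by combining sections \ref{smallp} and \ref{resol}.

\begin{prop}\label{combined}
Let $2j+2\le d$, let $E$ be spinorial, and let $h\in\mathbb N$. Suppose that $W_m^{\oplus a_m}\prec(A_{\le hm}\otimes E)^{\oplus b_m}$. Then there is $C>0$ such that
\[
\log|H_j(\Gamma,W_m)|=o\Bigl(\frac{b_m}{a_m}m^{N+1}\Bigr),\qquad\log|H_j(\Gamma,W_m)_{>Cm}|=O\Bigl(\frac{b_m}{a_m}m^N\Bigr).
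\]
\end{prop}
\begin{proof}
First let $W_m=A^*_{\le m}\otimes E$. The group $H=H_j(\Gamma,W_m)$ is finite by Lemma \ref{finite}. Corollary \ref{gain} with $T=m$ gives the second estimate. For the first, fix $T$. The group $H/\delta^{cm}H$ embeds into $H_j(\Gamma,W_m/\delta^{cm})$. By Lemma \ref{compare}(a), \eqref{subq} and Proposition \ref{small}, the logarithm of its order is $o(m^{N+1})$. So Corollary \ref{gain} gives
\[
\limsup_{m\to\infty}m^{-N-1}\log|H|\le C'/T.
\]
Now let $T\to\infty$.

In the general case put $H=H_j(\Gamma,W_m)^{\oplus a_m}$. By Lemma \ref{compare}(a) there is $c$ such that multiplication by $D=D_c(m)$ on $H$ factors through $H_j(\Gamma,A^*_{\le hm}\otimes E)^{\oplus b_m}$. So $DH$ is bounded by the first case. The quotient $H/DH$ has no prime divisor larger than $cm$. It embeds into $H_j(\Gamma,W_m^{\oplus a_m}/D)$, which is bounded by \eqref{subq} and Proposition \ref{small}.
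\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
Let $d=2n$. By \eqref{dual} it suffices to bound the homology of $\cS_m\otimes E$ and of its dual in degrees $j\le n-1$. By Lemma \ref{compare}(a) and (b), Proposition \ref{combined} applies to both, with $a_m=m^\nu$ and $b_m=1$. It gives the bound $o(m^{N-\nu+1})=o(m\rk\cS_m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Let $d=2n+1$. The isomorphisms behind \eqref{dual} respect primary parts. So it suffices to bound $H_j(\Gamma,W_m)$ for $j\le n-1$, where $W_m$ is $M_m$ or $M_m^*$.

Apply Proposition \ref{resolution} with both of its parameters equal to $1$ and with $W=W_m$. The trivial module is a direct summand of $A^*_{\le1}$. We obtain a fixed integer $\delta_0$, a fixed finite set of flats $\ell$ of dimensions $s\le j$, and fixed lattices $J(\ell)$, such that
\begin{equation}\label{lefschetz}
\log|\delta_0H_j(\Gamma,W_m)|\le C\sum_\ell\log\bigl|H_{j-s}(\Gamma_\ell,J(\ell)\otimes W_m)\bigr|.
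\end{equation}
The proof of Proposition \ref{resolution} bounds the left side by exhibiting a subquotient, so \eqref{lefschetz} also holds for the parts $H_{>P}$. Omitting $\delta_0$ costs only $O(\rk M_m)$.

Fix $\ell$. Since $d\ge2j+3$, \eqref{dimZ} gives
\[
2(j-s)+2\le\dim Z_\ell\le d-1.
\]
So Proposition \ref{combined} applies to $\Gamma_\ell$ in degree $j-s$. Let $E'$ be $J(\ell)\otimes E$ or $J(\ell)\otimes E^*$, according to the choice of $W_m$. It is a spinorial lattice for $\Gamma_\ell$. By Lemma \ref{compare}(a), (c) and (d),
\[
(J(\ell)\otimes W_m)^{\oplus a_m}\prec(A'_{\le3\nu m}\otimes E')^{\oplus b_m},\qquad b_mm^{N'}/a_m=O(\rk M_m).
\]
Hence every term on the right of \eqref{lefschetz} is $o(m\rk M_m)$, and the primes larger than $Cm$ contribute $O(\rk M_m)$ to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{vanish}, the right side of \eqref{CM} equals
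\[
(-1)^n\log|H^{n+1}(X,M_m)|+o(m\rk M_m).
\]
Now compare with Proposition \ref{analytic}.
\end{proof}

\begin{bmrk}
Of the lattice $M_m$ we have used only its complexification and the relation $M_m\prec\cH_m\otimes E$. So Theorem \ref{main} holds for every sequence of $\Gamma$-lattices $M_m'$ with $D_c(m)M_m\subset M'_m\subset M_m$. The first two constants are $C_1=1/(6\pi)$ and $C_2=1/(5\pi^2)$. For a hyperbolic $5$-manifold of the above type, for instance,
\[
\log|H^3(X,M_m)|\sim\frac{\vol(X)}{5\pi^2}\,m\rk M_m,
\]
while $H^2$ and $H^4$ are of smaller logarithmic order.
\end{bmrk}

\begin{bmrk}\label{limits}
Half-integrality ensures, through Lemma \ref{finite}, that the submanifolds have no rational homology in the relevant degrees. The direction $e_1$ ensures that the representations are realized on polynomials in one vector. A direction with $r$ non-zero entries requires $r$ vectors. The submanifolds then have codimension at least $r$, and for general $r$ their middle homology appears before the middle degree of $X$ is reached. The rays of \cite{MP1} have $r=n+1$, and a new idea seems to be needed for them.
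\end{bmrk}

\end{document}
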